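\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\GSp}{\op{GSp}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\GL}{\op{GL}}
\newcommand{\Gal}{\op{Gal}}
\newcommand{\Spec}{\op{Spec}}
\newcommand{\len}{\op{len}}
\newcommand{\rk}{\op{rk}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\bp}{\bar{\varphi}}

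\begin{document}
\title{Automorphy of Reducible Symplectic Mod $p$ Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 2$ and $p>4n$, and let $\br:G_\Q\to\GSp_{2n}(\bar\F_p)$ be an odd representation with image in a Borel subgroup. We impose two conditions that keep the diagonal characters away from the cyclotomic character. We show that $\br$ itself, and not only its semisimplification, is then the reduction of a lattice in the Galois representation of a cuspidal automorphic representation of $\GL_{2n}$ over $\Q$. This is the weak form of Serre's conjecture for $\br$. The proof places a lift of $\br$ and a symmetric power in the same ordinary family.
\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be an odd prime. Serre's conjecture, proved by Khare and Wintenberger \cite{KW}, says that an odd irreducible representation $G_\Q\to\GL_2(\bar\F_p)$ comes from a newform. When the representation is reducible, Eisenstein series account for its semisimplification. The real question is then whether the extension itself is the reduction of a stable lattice in the representation of a newform. Hamblen and Ramakrishna \cite{HR} answered this under some hypotheses, in two steps. They constructed an irreducible ordinary lift, and then deduced its modularity from the theorem of Skinner and Wiles \cite{SW}. Fakhruddin, Khare and Patrikis \cite{FKP2} later removed almost all the hypotheses.

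Ray \cite{Ray} carried out the first step for representations with values in a Borel subgroup of $\GSp_{2n}$. Lifting theorems for general reductive groups are proved in \cite{FKP2}, where it is conjectured that every odd mod $p$ representation, reducible or not, comes from a cuspidal automorphic representation. The second step has been missing for $n\geq2$. The results of Pan \cite{Pan} and Dotto--Thorne \cite{DT} concern rank two. The theorems of Thorne \cite{Tho} and Allen--Newton--Thorne \cite{ANT} allow any rank, but the residual constituents must be distinct and individually conjugate self-dual. A diagonal character of a symplectic representation of $G_\Q$ that becomes conjugate self-dual is equal to its dual partner, so these theorems do not apply.

In this paper we prove automorphy in every rank. Let $\op B\subset\GSp_{2n}$ be a Borel subgroup, and let $\mathfrak b\subset\g=\mathfrak{sp}_{2n}$ be the corresponding subalgebra. If $\br$ has image in $\op B$ and $\alpha$ is a root, write $\sigma_\alpha=\alpha\circ\br$. Let $\chi$ be the $p$-adic cyclotomic character and $\bar\chi$ its reduction. Fix an isomorphism $\bar\Q_p\simeq\mathbb C$.

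\begin{Th}\label{main}
Let $n\geq2$ and $p>4n$, and let $\br:G_\Q\to\op B(\bar\F_p)$ be continuous. Assume:
\begin{enumerate}
\item\label{h1} $\br$ is odd, that is, its similitude character is $-1$ on complex conjugation;
\item\label{h2} $\bar\chi$ does not lie in the group generated by the characters $\sigma_\alpha$;
\item\label{h3} $H^0(G_p,(\g/\mathfrak b)(\bar\chi))=0$.
\end{enumerate}
Let $\ell_1<\dots<\ell_{2n}$ be integers with $\ell_i+\ell_{2n+1-i}=2n-1$. Then there is a regular algebraic, essentially self-dual, cuspidal automorphic representation of $\GL_{2n}(\mathbb A_\Q)$ whose $p$-adic Galois representation has a model $\rho:G_\Q\to\GSp_{2n}(\bar\Z_p)$ such that
\begin{enumerate}
\item[(a)] the reduction of $\rho$ is $\br$;
\item[(b)] the image of $\rho$ is Zariski dense in $\GSp_{2n}$;
\item[(c)] $\rho$ is ordinary at $p$, with Hodge--Tate weights $\ell_1,\dots,\ell_{2n}$.
\end{enumerate}
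\end{Th}

Condition \eqref{h2} says that $\zeta_p$ is not in the field cut out by the adjoint representation, a familiar hypothesis in automorphy lifting. Condition \eqref{h3} is Tilouine's $(\op{REG})^*$, which is also assumed in \cite{Ray}. It holds if no $\sigma_\alpha$ with $\alpha>0$ agrees with $\bar\chi$ on $G_p$. There is no condition on the size of the image or on the ramification away from $p$, and the diagonal characters may be repeated. On the other hand, neither \eqref{h2} nor the bound $p>4n$ follows from the hypotheses of \cite{Ray}. Our lifts are defined over ramified rings, and we do not claim that the particular lifts constructed in \cite{Ray} are automorphic.

The method uses no Taylor--Wiles patching beyond what is contained in the quoted theorems on Hilbert modular forms. We apply Ramakrishna's method \cite{Ram} to construct a whole \emph{family} of Galois representations. One member of the family lifts $\br$, and another is a symmetric power of a two-dimensional representation. Automorphy then spreads along the family.

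Several ingredients come from earlier work. The use of auxiliary primes in pairs is due to Khare, Larsen and Ramakrishna \cite{KLR}, and was developed in \cite{HR,Ray,FKP1,FKP2}. Killing Selmer groups up to bounded torsion is the idea of \cite{FKP1}. Khare \cite{Kha} first used Steinberg primes in place of patching. Points over $k[[t]]$ are central to \cite{SW}, and we move between local components by Taylor's argument \cite{Tay}. Luo \cite{Luo} also passes from characteristic $p$ to highly ramified rings, in order to construct lifts that are not required to be geometric.

\section{Notation}
\begin{itemize}
\item Put $N=2n$ and $G=\GSp_N$. We use an antidiagonal form, so $\op B$ is upper triangular. Let $\mathcal T$ be the diagonal torus, $\mathfrak n$ the nilradical of $\mathfrak b$, and $\lambda(y)=\op{diag}(y^{N-1},y^{N-3},\dots,y^{1-N})$. For an ideal $I$, the congruence subgroup of level $I$ is $\Sp_N(I)$, and likewise for $\op{SL}_2$.
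\item Write $\mathfrak{sl}_N=\g\oplus\mathfrak p$ as a $G$-module. Under $\op{Sym}^{N-1}:\GL_2\to G$ we have $\mathfrak{sl}_N=\bigoplus_{i=1}^{N-1}\mathfrak s_i$, where $\mathfrak s_i=\op{Sym}^{2i}\otimes\det^{-i}$. The summands with $i$ odd make up $\g$. Since $p>2N$, the modules $\g,\mathfrak p,\mathfrak s_i$ are absolutely irreducible in characteristic $p$. Also $\exp X$ is defined when $X^N=0$, and $\op{Ad}(\exp cX)$ is a polynomial in $c$ of degree less than $p-1$.
\item The diagonal part of $\br$ is $\bp=\op{diag}(\varphi_1,\dots,\varphi_N)$, and its similitude character is $\bar\kappa$. After a twist we assume $\varphi_1=1$. Then $\bar\kappa$ and all $\varphi_i$ lie in the group $\mathcal X$ generated by the $\sigma_\alpha$.
\item Square brackets denote Teichm\"uller lifts. Put $\langle\chi\rangle=\chi[\bar\chi]^{-1}$ and $\kappa=[\bar\kappa]\langle\chi\rangle^{1-N}$. The Hodge--Tate weight of $\chi$ is $-1$. For topologically nilpotent $f$, put $\Psi_f=(1+f)^{\log\langle\chi\rangle/\log(1+p)}$.
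\item $R$ is the set of primes other than $p$ at which $\br$ ramifies, and $S=R\cup\{p\}$.
\item $G_v\supset I_v$ are decomposition and inertia groups, $\sigma_v$ is an arithmetic Frobenius, and $\tau_v$ generates the pro-$p$ part of tame inertia. We normalize $\tau_v$ using a fixed $\zeta_p$.
\item $k$ is a large finite field, and $\cO$ is a large $p$-adic ring of integers with residue field $k$ and uniformizer $\varpi$. We write $V^*$ for the Cartier dual and $\len$ for length.
\end{itemize}

\section{The General Strategy}
We choose totally real abelian fields $F_1\subset F$ such that $\bp$ is a symmetric power on $G_F$. The proof has four steps.
\begin{enumerate}
\item We construct a representation of $G_F$ over $k[[t,x]]/(t,x)^J$. On the $t$-axis it extends to $G_\Q$ and has a lattice with reduction $\br$. On the $x$-axis it is the symmetric power of a two-dimensional representation of $G_{F_1}$. Only $O(\log J)$ auxiliary primes are used (Section \ref{s6}).
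\item With $O(\log J)$ further primes, we make the dual Selmer groups on both axes have length $O(\log J)$ (Section \ref{s7}).
\item As $\log J$ is much smaller than $J$, Hensel's lemma gives true representations on both axes, and a true family joining them over a connected affinoid (Section \ref{s8}).
\item The symmetric power lies in a Hida family. We deduce the same for the other end, and specialize to characteristic zero (Section \ref{s9}).
\end{enumerate}
Constants, including those implied by $O(\cdot)$, never depend on $J$.

We use the standard presentation of a global deformation ring over the local ones. Let $F'$ be totally real, let $H$ be $G$ or $\GL_2$, and let $\mathfrak h$ be the Lie algebra of $H^{\rm der}$. Let $\bar\varrho:G_{F'}\to H(k)$ satisfy $H^0(G_{F'},\mathfrak h^*)=0$. Let $\Sigma$ be a finite set of finite places, containing those above $p$, outside which inertia has image of order prime to $p$. We consider lifts with the same property and with a fixed similitude character. Let $\cR^{\rm loc}$ be the completed tensor product of the local lifting rings at $\Sigma$.

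\begin{Lemma}\label{pres}
The tuples $(\varrho,(g_v)_{v\in\Sigma})$, with $\varrho$ a lift and $g_v\in H^{\rm der}$ residually trivial, are represented by a ring
\[\cR^{\rm loc}[[y_1,\dots,y_a]]/(\Phi_1,\dots,\Phi_b),\qquad a-b=\dim\mathfrak h-\sum_{v\mid\infty}h^0(G_v,\mathfrak h).\]
Here the map from $\cR^{\rm loc}$ classifies the representations $g_v^{-1}\varrho|_{G_v}g_v$.
\end{Lemma}
\begin{proof}
In terms of compactly supported cohomology, the relative tangent space has dimension $\dim\mathfrak h+h^1_c$, and the relative obstructions lie in $H^2_c$. We have $h^0_c=0$, and $h^3_c=0$ by duality. The Euler characteristic formulas then give $h^2_c-h^1_c=\sum_{v\mid\infty}h^0(G_v,\mathfrak h)$.
\end{proof}

\section{Preliminaries}
\subsection{The fields}
Choose odd quadratic Dirichlet characters $\eta,\eta',\eta''$, with distinct prime conductors greater than $3$, that are trivial on $G_v$ for all $v\in S$. By the Grunwald--Wang theorem there are even characters $\xi_1,\xi_2$ of order prime to $p$, unramified at $S$ and at the conductors of $\eta,\eta'$, such that
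\[\bar\kappa_1:=\bar\kappa\xi_1\text{ is nontrivial on }G_p,\qquad \xi_2=\bar\chi\text{ on }G_v\text{ for }v\in R.\]
Let $F_0$ be cut out by the even characters in the group generated by $\mathcal X,\eta\eta',\eta'',\xi_1,\xi_2$. On $G_{F_0}$ we have $\bar\kappa=\bar\kappa_1=\eta''$ and $\{\varphi_i,\varphi_{N+1-i}\}=\{1,\bar\kappa\}$. Put $\bar r=\op{diag}(1,\bar\kappa_1)$. There is therefore $\dot w\in\Sp_N(k)$, normalizing $\mathcal T$, such that
\[\iota:=\dot w\op{Sym}^{N-1}\dot w^{-1}\quad\text{satisfies}\quad\iota\circ\bar r=\bp\ \text{ on }G_{F_0}.\]

Writing $\dot w$ as a product of root elements, we find $g(U)\in\Sp_N(k[U])$ with $g(0)=1$ and $g(1)=\dot w$. Let $a_0\geq1$ bound the degree in $U$ of conjugation by $g(U)$. Fix $j_0\geq N(a_0+1)$ prime to $p$, and put $m=5j_0$.

Let $k_0$ be a finite field that is large enough for all the data so far, including the residue fields of $F_0$ at $p$, and for the character $\theta$ and the minimal lifts used in Section \ref{s9}. Let $k/k_0$ have odd degree, so large that the odd number $d_1=|k^\times|/|k_0^\times|$ satisfies
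\begin{equation}\label{d1}
d_1\geq 4m^2N^3[F_0:\Q][k:\F_p]+2N|R|.
\end{equation}
By Grunwald--Wang there is a cyclic field $F_1$ of degree $d_1$ in which $p$ splits, the primes of $R$ are inert, and the primes ramified in $F_0$ are unramified. Put $F=F_0F_1$ and $d=[F:\Q]$, and let $E/F$ be cut out by $\eta$. Write $\Delta=\Gal(F/\Q)=\Delta_0\times\Delta_1$, where $\Delta_i=\Gal(F_i/\Q)$. The group $\Omega=\Gal(E(\bp,\zeta_p)/\Q)$ is abelian, of order prime to $p$.

\begin{Lemma}\label{fields}
\begin{enumerate}
\item $d$ is even. The extension $E/F$ is unramified at all finite places and split above $S$.
\item At places of $F$ above $S$, the representation $\bp$ is trivial. At places above $R$, so is $\bar\chi$.
\item There is $z\in\Omega$ fixing $E(\bp)$ with $\bar\chi(z)\neq1$. There is $z'\in\Omega$ fixing $F(\bp)$ with $\eta(z')=-1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The first two parts hold by construction, since $E/F$ is also cut out by $\eta'$. A character of $\Gal(E(\bp)/\Q)$ is the product of an element of $\mathcal X$ and a character unramified at $S$. If the product were $\bar\chi$, the second factor would be unramified everywhere, hence trivial. This contradicts \eqref{h2}. A character of $\Gal(F(\bp)/\Q)$ that ramifies at the conductor of $\eta$ also ramifies at that of $\eta'$, so it is not $\eta$.
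\end{proof}

\subsection{The target group}
Put
\[\cB=k[[t,x_\delta:\delta\in\Delta]]/(x_\delta x_{\delta'}:\delta\neq\delta'),\qquad x=\sum_\delta x_\delta,\]
with maximal ideal $\mathfrak m$. Its spectrum consists of $d$ planes glued along the $t$-axis. We identify the ring of each plane with $k[[t,x]]$, and write $u^{(\delta)}$ for the restriction of $u$ to the plane $\delta$. Let $\vartheta=\bp\cdot(\iota\bar r)^{-1}:\Delta\to\mathcal T(k)$, and let $\bar\delta$ be the image of $\delta$ in $\Delta_1$.

Let $P$ be the group of $u\in\Sp_N(\mathfrak m)$ for which there are $h_\epsilon\in\op{SL}_2(xk[[x]])$, $\epsilon\in\Delta_1$, with
\[u^{(\delta)}\equiv\vartheta(\delta)\,\iota(h_{\bar\delta})\,\vartheta(\delta)^{-1}\pmod t\qquad\text{for all }\delta.\]
An element $\gamma\in\Omega$ acts on $P$ by $({}^\gamma u)^{(\gamma\delta)}=\bp(\gamma)u^{(\delta)}\bp(\gamma)^{-1}$. This permutes the $h_\epsilon$ and conjugates them by $\bar r(\gamma)$. Put $\cG=P\rtimes\Omega$. The elements $z,z'$ are central in $\cG$. Let $\cG_F$ and $\cG_{F_1}$ be the subgroups fixing $F$ and $F_1$. There are three representations
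\begin{align*}
\op{pr}&:\cG_F\to G(k[[t,x]]),&(u,\gamma)&\mapsto u^{(1)}\bp(\gamma),\\
\op{pr}_t&:\cG\to G(k[[t]]),&(u,\gamma)&\mapsto (u^{(1)}\bmod x)\,\bp(\gamma),\\
\op{pr}_x&:\cG_{F_1}\to\GL_2(k[[x]]),&(u,\gamma)&\mapsto h_1\bar r(\gamma).
\end{align*}
The first reduces to $\op{pr}_t$ modulo $x$, and to $\iota\circ\op{pr}_x$ modulo $t$.

Put $P_i=P\cap\Sp_N(\mathfrak m^i)$. Let $\fu\subset\g\otimes\mathfrak m$ be the Lie algebra defined by the analogous condition modulo $t$. It is graded, $\fu=\prod_{i\geq1}\fu_i$, and it is generated in degrees at most $2$ as a $k[[t,x]]$-module. We have $P_i/P_{2i}=\fu_{\geq i}/\fu_{\geq2i}$. The Borel subgroup $\dot w\op B\dot w^{-1}$ gives a triangular decomposition $\fu=\fu^-\oplus\fu^0\oplus\fu^+$. Call $X\in\fu$ \emph{admissible} if it is $P$-conjugate to an element of $\fu^+$ or $\fu^-$, and is regular nilpotent at the generic point of each of the $d+1$ axes.

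\begin{Lemma}\label{gen}
\begin{enumerate}
\item $[\fu_i,\fu_j]=\fu_{i+j}$ for $i,j\geq2$. Hence $P_m$ is topologically generated by any set of its elements whose leading terms span the $\F_p$-spaces $\fu_i$, $m\leq i<2m$.
\item There is a finite set $\mathcal Y$ of pairs $(f,X)$, with $f\in k[[t,x]]$ and $X$ admissible, such that the closed $\F_p[P_m]$-module generated by the elements $fX$ contains $\fu_{\geq4}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Consider the monomials $t^ax_\delta^b$ of degree $i+j$. For $a\geq2$ use $[\g,\g]=\g$. For $a=1$ use $[\iota(\mathfrak{sl}_2),\g]=\g$. For $a=0$ use $[\mathfrak{sl}_2,\mathfrak{sl}_2]=\mathfrak{sl}_2$.

(2) Fix admissible $X_\pm\in\fu^\pm$. For $Y\in\fu^\pm$, the element $Y+(t+x)^iX_\pm$ is admissible when $i$ is large. So the $k[[t,x]]$-span of the admissible elements contains $\fu^\pm$. This span is stable under $\op{Ad}(\exp cY)$ for $c\in\F_p$, hence under $\op{ad}Y$. By (1) it contains $\fu_{\geq4}$. Choose $\mathcal Y$ so that the additive span of the $fX$ contains $\fu_i$ for $4\leq i<m+4$, and apply (1) again.
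\end{proof}

\subsection{The initial data}
Put
\[s=t+x^m,\qquad f_0=ts^{a_0},\qquad f_1=s^m,\qquad f_2=txf_1.\]
The representation $\lambda(f_0)\br\lambda(f_0)^{-1}$ is integral and congruent to $\bp$ modulo $t$. Placing it on every plane gives a homomorphism $\beta:G_\Q\to\cG$.

At $p$ we need a different local homomorphism. By \eqref{h3} and local duality, $H^2(G_p,\mathfrak n)=0$. So $\br|_{G_p}$ has an upper triangular lift to $k[[f_1,f_2]]$ with diagonal part
\begin{equation}\label{diag}
\bp\cdot\lambda(\Psi_{f_1})\cdot\op{diag}(\Psi_{f_2},1,\dots,1,\Psi_{f_2}^{-1}).
\end{equation}
Conjugate this lift by $\lambda(f_0)$ and write the result as $\gamma\mapsto u(\gamma)\bp(\gamma)$. Then $u\equiv1\pmod{s^{a_0}}$. By Lemma \ref{fields}(2), we can choose $\mathcal T(k)$-conjugates $g_\delta$ of $g$ with $g_{\gamma\delta}=\bp(\gamma)g_\delta\bp(\gamma)^{-1}$ for $\gamma\in G_p$. Set
\[u^{(\delta)}(\gamma)=g_\delta(x^m/s)\,u(\gamma)\,g_\delta(x^m/s)^{-1}.\]
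This matrix is integral and congruent to $u(\gamma)$ modulo $x^m$. Modulo $t$ it equals $\iota(\op{diag}(\Psi_{f_1},\Psi_{f_1}^{-1})(\gamma))$. We obtain a homomorphism $\beta_p:G_p\to\cG$ with $\beta_p\equiv\beta\pmod{P_m}$.

We equip $\beta_p$ with the flags obtained by applying $g_\delta(x^m/s)$ to the standard flag. On the $t$-axis this is the standard flag. On the $x$-axes it comes from the standard flag of $\GL_2$.

\subsection{The adjoint modules}
Let $\mathscr W$ be the following finite set of $\cG$-modules:
\begin{align*}
&\text{type I, via }\op{pr}_t:&&\g\otimes\psi,\quad\mathfrak p\otimes\eta\psi&&(\psi\in\widehat\Delta),\\
&\text{type II, via }\op{pr}_x:&&\op{Ind}_{\cG_{F_1}}^{\cG}(\mathfrak s_i\otimes\eta^{i+1}\psi)&&(\psi\in\widehat\Delta_0,\ 1\leq i<N).
\end{align*}
The direct sum of the modules of either type is $\op{Ind}_{\cG_F}^{\cG}(\g\oplus\mathfrak p\otimes\eta)$, taken on the corresponding axis. When we treat all $W\in\mathscr W$ together, we rename $x$ as $t$ in type II. We put $O=k[[t]]$, $K=k((t))$ and $W_K=W\otimes_OK$.

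Let $\Gamma\subset\cG$ be a subgroup that contains $P_m$ and surjects onto $\Omega$. There are finitely many such subgroups. Each is topologically finitely generated and contains $z$ and $z'$.

\begin{Lemma}\label{indep}
There is $c$ such that the closure of the image of $\F_p[\Gamma]$ in $\prod_W\op{End}_O(W)$ contains $t^c\prod_W\op{End}_O(W)$.
\end{Lemma}
\begin{proof}
Let $X\in\g$ be a root vector and $f\in t^mk[[t]]$. The powers of $\exp(fX)$ lie in $P_m$ and act trivially in type II. So the image contains the operator that is $f\op{ad}X$ in type I and zero in type II. These operators generate an open subring, without identity, of $\op{End}_O(\g)\times\op{End}_O(\mathfrak p)$. Hence the image contains an open ideal of $O$, acting by scalars in type I and by zero in type II. The factors $\op{SL}_2$ give the same statement with the types exchanged. The modules $W_K$ of a given type are absolutely irreducible and pairwise non-isomorphic under $\Gamma$, so the density theorem finishes the proof.
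\end{proof}

\begin{Lemma}\label{der}
Map $\cB$ to $K$ by $x_\delta\mapsto0$. Every class in $H^1(P_m,\g_K)$ is represented by $u\mapsto\partial(u)u^{-1}$ for a continuous derivation $\partial:\cB\to K$.
\end{Lemma}
\begin{proof}
Put $I=t^m\cB$, and let $\bar b$ denote the image of $b$ in $K$. The normal subgroup $\Sp_N(I^2)$ has no invariants in $\g_K$, so restriction to it is injective. View a cocycle $\phi$ as a homomorphism $\tilde\rho:\Sp_N(I)\to\Sp_N(K[\varepsilon])$. After conjugation, $\tilde\rho$ maps some regular diagonal element to a diagonal matrix. It then does so for all diagonal elements.

Let $u_\alpha$ be a root homomorphism. For diagonal $y\in\Sp_N(I)$ and $b\in I$,
\[\phi(u_\alpha(\alpha(y)b))\equiv\op{Ad}(y)\phi(u_\alpha(b))\pmod{\g_\alpha}.\]
Taking $y\in\ker\alpha$ shows that $\phi(u_\alpha(b))$ has no component on roots other than $\pm\alpha$. Its $(-\alpha)$-component $\phi_-(b)$ is additive, and $\phi_-(b'b)=((1+\bar b')^{-1}-1)\phi_-(b)$ for $b'\in I$. The left side is additive in $b'$, which forces $\phi_-=0$. The toral component is then additive and invariant under $b\mapsto(1+b')b$, so it vanishes on $I^2$. Thus $\tilde\rho(u_\alpha(b))=u_\alpha(\mu_\alpha(b))$ for $b\in I^2$, with $\mu_\alpha$ additive.

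Conjugating by diagonal elements gives $\mu_\alpha(b'b)=\nu_\alpha(b')\mu_\alpha(b)$, where $1+\nu_\alpha(b')=\alpha(\tilde\rho(y))$ whenever $\alpha(y)=1+b'$. So $\nu_\alpha$ is additive and multiplicative on $I$. It extends to a ring homomorphism $\cB\to K[\varepsilon]$, and $\mu_\alpha=c_\alpha\nu_\alpha$ with $c_\alpha\in1+\varepsilon K$.

If $\alpha+\alpha'$ is a root, the commutator formula gives $\mu_\alpha(b)\mu_{\alpha'}(b')=\mu_{\alpha+\alpha'}(bb')$. Since $n\geq2$, all $\nu_\alpha$ are therefore equal to one $\nu$, and $c_{\alpha+\alpha'}=c_\alpha c_{\alpha'}$. Comparing the toral parts of $u_\alpha(b)u_{-\alpha}(b')$ in the opposite big cell gives $c_\alpha c_{-\alpha}=1$. After a diagonal conjugation all $c_\alpha$ are $1$. Then $\tilde\rho$ is induced by $\nu$ on $\Sp_N(I^2)$, which is generated by root elements and diagonal elements.
\end{proof}

\section{Auxiliary Primes}
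In the first two lemmas, $L/\Q$ is a finite Galois extension containing $\zeta_p$, and $V$ is a finite $\F_p[\Gal(L/\Q)]$-module. We assume that a central element $z$ acts trivially on $V$ and nontrivially on $\zeta_p$. Then $V^*$ has no invariants, and restriction to $G_L$ is injective on $H^1(G_\Q,V^*)$.

Let $\Sigma$ be a finite set of primes containing $p$ and the primes ramified in $L$. Call $\Sigma$ \emph{large} if every class in $H^1(G_{\Q,\Sigma},V)$ or $H^1(G_{\Q,\Sigma},V^*)$ that is trivial at $\Sigma$ is trivial at all primes. Every $\Sigma$ lies in a large set. Let $L'$ be the maximal elementary abelian $p$-extension of $L$ unramified outside $\Sigma$.

At a prime $v\equiv1\pmod p$ outside $\Sigma$, the local pairing of an unramified class $\phi$ with a class $h$ is $\langle\phi(\sigma_v),h(\tau_v)\rangle$, up to a fixed sign. We are free to choose the decomposition group at an auxiliary prime.

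\begin{Lemma}\label{pair}
Let $\Sigma$ be large, let $\gamma_1,\gamma_2\in\Gal(L'/\Q(\zeta_p))$, and let $Y_i\subset V^{\gamma_i}$ be subgroups. There are additive maps
\[\op{loc}_i:Y_i\to\bigoplus_{w\in\Sigma}H^1(G_w,V),\qquad b_{ij}:Y_i\to V/(\gamma_j-1)V\]
with the following property. For any $a_1,a_2\in\F_p[\Gal(L/\Q)]$ there are distinct primes $v_1,v_2\notin\Sigma$ with $\sigma_{v_i}|_{L'}=\gamma_i$, and additive maps $h_i:Y_i\to H^1(G_{\Q,\Sigma\cup\{v_i\}},V)$, such that for $\{i,j\}=\{1,2\}$
\begin{gather*}
h_i(y)|_\Sigma=\op{loc}_i(y),\qquad h_i(y)(\tau_{v_i})=y,\\
h_i(y)(\sigma_{v_i})=b_{ii}(y),\qquad h_i(y)(\sigma_{v_j})=b_{ij}(y)+a_iy.
\end{gather*}
\end{Lemma}
\begin{proof}
For each prime of $L'$ outside $\Sigma$ with Frobenius $\gamma_i$, choose $G_v,\sigma_v,\tau_v$ above it. Since $\Sigma$ is large, Poitou--Tate duality gives cocycles $h_v(y)$ on $G_{\Q,\Sigma\cup\{v\}}$, additive in $y\in Y_i$, with value $y$ at $\tau_v$. In the same way it gives $h_v^*(y^*)$ for $y^*\in(V^*)^{\gamma_i}$.

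For $i=1$, combine these into one cocycle $\mathbf h_v$ with values in $\op{Hom}(Y_1,V)\oplus\op{Hom}((V^*)^{\gamma_1},V^*)$. The images of the inertia groups above $v$ generate the submodule $\mathbf M$ generated by the pair of inclusions. As $z$ has different eigenvalues on the two summands, $\mathbf M$ consists of all pairs $(y\mapsto ay,\ y^*\mapsto a'y^*)$, with $a$ and $a'$ in the group ring. By the definition of $L'$ we have $\mathbf h_v(G_{L'})=\mathbf M$. For distinct $v$, the joint image of $G_{L'}$ is the full product, by ramification.

Fix a lift $\tilde\gamma_2\in G_\Q$. Choose an infinite set $\mathcal C_1$ of primes with Frobenius $\gamma_1$ on which $\mathbf h_v|_\Sigma$, $\mathbf h_v(\sigma_v)$ and $\mathbf h_v(\tilde\gamma_2)$ are constant. Choose a set $\mathcal C_2$ of positive upper density among the primes with Frobenius $\gamma_2$, on which $h_v|_\Sigma$ and $h_v(\sigma_v)$ are constant. These constants define $\op{loc}_i$, $b_{ii}$ and $b_{12}$.

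Fix $(a,a')\in\mathbf M$. Say that $v_2$ \emph{matches} $v_1$ if
\[\mathbf h_{v_1}(\sigma_{v_2})\equiv\mathbf h_{v_1}(\tilde\gamma_2)+(a,a')\pmod{(\gamma_2-1)\mathbf M}.\]
By Chebotarev, the proportion of primes with Frobenius $\gamma_2$ that match none of $q$ given members of $\mathcal C_1$, lying over distinct rational primes, is at most $(1-|\mathbf M|^{-1})^q$. So some $v_2\in\mathcal C_2$ matches some $v_1\in\mathcal C_1$.

Taking $a=a_1$ gives the formula for $h_1(y)(\sigma_{v_2})$. The reciprocity law for $h_{v_1}^*(y^*)\cup h_{v_2}(y)$ gives
\[\langle y^*,h_{v_2}(y)(\sigma_{v_1})\rangle=\mathbf b(y^*,y)\pm\langle a'y^*,y\rangle,\]
where the bilinear form $\mathbf b$ depends only on the constants above. The group $(V^*)^{\gamma_1}$ is dual to $V/(\gamma_1-1)V$, so $\mathbf b$ defines $b_{21}$. Take $a'$ adjoint to $\pm a_2$.
\end{proof}

\begin{Lemma}\label{step}
Let $1\to V\to\tilde H\to H\to1$ be an extension of finite groups. Let $\varrho:G_{\Q,\Sigma}\to H$ cut out $L$, and suppose given lifts of $\varrho|_{G_w}$ to $\tilde H$ for $w\in\Sigma$. Suppose that $y$ generates $V$ as a Galois module, and that $u\in\tilde H$ commutes with $y$ and maps into $\varrho(G_{\Q(\zeta_p)})$.

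Then there are two primes $v_1,v_2\equiv1\pmod p$ and a lift $G_{\Q,\Sigma\cup\{v_1,v_2\}}\to\tilde H$ which, up to conjugation by $V$ at each prime, restricts to the given lifts at $\Sigma$ and sends $(\sigma_{v_i},\tau_{v_i})$ to $(u,y)$.
\end{Lemma}
\begin{proof}
Make $\Sigma$ large, prescribing unramified lifts at the added primes. A class in $H^1(G_{\Q,\Sigma},V^*)$ that is trivial at $\Sigma$ vanishes on $G_L$, so it is zero. By duality, $\varrho$ has a lift $\varrho'$ unramified outside $\Sigma$. Let $\mathbf e\in\bigoplus_\Sigma H^1(G_w,V)$ be the difference between the given local lifts and $\varrho'$.

Consider the map $G_L\to H^1(G_{\Q,\Sigma},V^*)^\vee$ sending $\gamma$ to $\phi\mapsto\langle\phi(\gamma),y\rangle$. It is surjective, since a submodule $\phi(G_L)$ orthogonal to $y$ is zero. We can therefore choose $\gamma\in G_{\Q(\zeta_p)}$, with $\varrho(\gamma)$ the image of $u$, such that $\phi\mapsto\langle\phi(\gamma),y\rangle$ is any prescribed functional.

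Apply Lemma \ref{pair} with $\gamma_1=\gamma_2=\gamma$ and $Y_i=\F_py$. By reciprocity, $\op{loc}_i(y)$ pairs with $\phi$ to give $\pm\langle\phi(\gamma),y\rangle$. Since $p$ is odd, we can thus arrange that $\mathbf e-\op{loc}_1(y)-\op{loc}_2(y)$ is orthogonal to every $\phi$. It is then the restriction of a class $h_0\in H^1(G_{\Q,\Sigma},V)$.

Twist $\varrho'$ by $h_0+h_1(y)+h_2(y)$. The result is correct at $\Sigma$ and on $\tau_{v_i}$. The values of $\varrho'$ and $h_0$ at $\sigma_{v_i}$ depend only on $\gamma$. As $y$ generates $V$, we can choose $a_1,a_2$ so that both Frobenius elements map to $V$-conjugates of $u$.
\end{proof}

The deformation condition at the auxiliary primes is the following. For $\GL_2$, read $N=2$.

\begin{Lemma}\label{st}
Let $v\equiv1\pmod p$. Consider lifts of the trivial representation $G_v\to G(k)$ with similitude $\chi^{1-N}$. Their lifting ring has a conjugation-invariant quotient $\cR_v^{\rm St}$, equidimensional of dimension $1+\dim\g$, over which the trace is $\sum_{i=0}^{N-1}\chi^{-i}$. It contains every $k[[t]]$-point at which $\sigma_v$ is generically regular unipotent and $\tau_v$ is unipotent.
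\end{Lemma}
\begin{proof}
Let $X\in\mathfrak n$ be a sum of simple root vectors. Consider the conjugates of the pairs
\[(\sigma_v,\tau_v)=(\op{diag}(1,v^{-1},\dots,v^{1-N})\,u,\ \exp X),\]
with $u$ unipotent and centralizing $X$. Their Zariski closure over $\cO$ is irreducible of dimension $1+\dim\g$. Complete it at the trivial point. In characteristic $p$ a unipotent $\tau_v$ has order dividing $p$, so it commutes with $\sigma_v$. The special fibre contains all commuting unipotent pairs with $\tau_v$ regular. If instead $\sigma_v$ is regular, then $\tau_v\exp(c\log\sigma_v)$ is regular for generic $c$, so the pair is a limit of such pairs.
\end{proof}

\section{Lifting to High Precision}\label{s6}
\begin{Prop}\label{approx}
For every $J\geq m$ there are a nonempty set $Q$ of $O(\log J)$ primes, split in $E(\bp,\zeta_p)$ and disjoint from $S$, and a homomorphism $\rho_J:G_\Q\to\cG/P_J$ with the following properties.
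\begin{enumerate}
\item $\rho_J\equiv\beta\pmod{P_{3j_0}}$, and the preimage $\Gamma\subset\cG$ of its image contains $P_m$.
\item $\rho_J|_{G_E}$ is unramified outside $S\cup Q$.
\item For $v\in S\cup Q$, the restriction $\rho_J|_{G_v}$ lifts to a homomorphism $\rho_v:G_v\to\cG$. For $v=p$ this is a $P_{3j_0}$-conjugate of $\beta_p$, and for $v\in R$ of $\beta|_{G_v}$. For $v\in Q$ it is a $P$-conjugate of
\[\sigma_v\mapsto\exp((t+x)^mX),\qquad\tau_v\mapsto\exp(f'X),\]
where $f'\in(t,x)^{3j_0}$ and $X$ occurs in $\mathcal Y$.
\end{enumerate}
\end{Prop}
\begin{proof}
Start with $\beta$ modulo $P_m$. Prescribe the local lift $\beta_p$ at $p$, and $\beta|_{G_v}$ at the other primes where $\beta$ ramifies. At a fixed finite set of primes where $\beta$ is trivial, prescribe unramified lifts whose Frobenius elements are generators of $P_m$ as in Lemma \ref{gen}(1). Conjugation by $P$ does not change leading terms. So at every stage the image will contain the image of $P_m$.

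Suppose that we have a solution modulo $P_{5j}$, with $j\geq j_0$. In the Galois module $P_{3j}/P_{6j}$, consider the submodule $V'$ generated by the $4|\mathcal Y|$ elements
\[y=\exp(t^{aj}x^{(3-a)j}fX),\qquad0\leq a\leq3,\quad(f,X)\in\mathcal Y.\]
By Lemma \ref{gen}(2), it contains the image of $(t^j,x^j)^3\fu_{\geq4}\supset\fu_{\geq4j+4}\supset\fu_{\geq5j}$. So our solution is defined modulo $V'$.

Filter $V'$ by adding the generators one at a time. Apply Lemma \ref{step} to each cyclic quotient, from the top down, with $u=\exp((t+x)^mX)$. At each new prime, prescribe the lift $(\sigma_v,\tau_v)\mapsto(u,y)$ from then on. This gives a solution modulo $P_{6j}$ that agrees with the old one modulo $P_{3j}$, with at most $8|\mathcal Y|$ new primes. Replace $j$ by $\lfloor6j/5\rfloor$ and repeat $O(\log J)$ times.
\end{proof}

\section{Annihilating the Dual Selmer Groups}\label{s7}
Let $W\in\mathscr W$ and $v\in S\cup Q$, and let $G_v$ act on $W$ through $\rho_v$. Let $Z_v\subset Z^1(G_v,W)$ consist of the cocycles whose class in $H^1(G_v,W_K)$ satisfies the following condition.
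\begin{itemize}
\item For $v\in Q$, the class is trivial on $\sigma_v$.
\item For $v\in R$, the class is unramified in type I, and zero in type II.
\item For $v=p$, let $W^+\supset W^{++}$ be the triangular and strictly triangular parts of $W$ for the flags. The class comes from $H^1(G_p,W^+_K)$, and its image in $\op{Hom}(G_w^{\rm ab},W_K^+/W_K^{++})$ kills the torsion subgroup. Here $w$ is the place of $F$ above $p$ determined by $G_p$. For the single module $W=\g$, we require this image to be unramified. We call this \emph{fixing the weight}.
\end{itemize}
Each $Z_v$ is saturated and contains the coboundaries.

For $v\in Q$ we have $(\tau_v-1)^{p-1}=0$ on $W$. So the cocycles vanishing at $\sigma_v$ correspond to $W^{\sigma_v}$, and $\rk Z_v=\rk W$. For $v\in R$ the rank is $\rk W$ in type I, and $\rk W-h^0(G_v,W_K)$ in type II.

At $p$, the characters on $W^{++}$ and $W/W^+$ have infinite order, so the groups $H^0$ and $H^2$ of these modules vanish over $K$. The torsion-free pro-$p$ quotient of $G_w^{\rm ab}$ is the sum of the regular and trivial representations of $\Gal(F_w/\Q_p)$. It follows that $\rk Z_p=\rk W+\rk W^+$, less $n$ when the weight is fixed.

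Put $e_W=\sum_v(\rk Z_v-\rk W)-\rk W^{G_\infty}$. Since $\bar\kappa$, $\bar\kappa_1$ and $\eta$ are odd, $\rk W^{G_\infty}=\rk W^{++}$. Hence
\begin{equation}\label{eW}
\begin{gathered}
e_{\g}=0,\qquad e_{\g\otimes\psi}=n\ \ (\psi\neq1),\qquad e_{\mathfrak p\otimes\eta\psi}=n-1,\\
e_W=d_1-\sum_{v\in R}h^0(G_v,W_K)\geq d_1-2N|R|\quad\text{in type II}.
\end{gathered}
\end{equation}

Our auxiliary primes will not detect classes inflated from $\Gamma$, so we need a bound on those.

\begin{Lemma}\label{infl}
The classes in $H^1(\Gamma,W_K)$ that satisfy the condition at $p$ form a space of dimension at most $e_W$.
\end{Lemma}
\begin{proof}
For $W=\mathfrak p\otimes\eta\psi$, the central element $z'$ acts by $-1$, and the cohomology vanishes.

Let $W=\g\otimes\psi$. The derivations $\cB\to K$ have the basis $\partial_t,\partial_{x_\delta}$, which spans the trivial plus the regular representation of $\Delta$. By Lemma \ref{der}, the dimension is at most $1$ if $\psi\neq1$. If $\psi=1$, the classes come from $\partial=a\partial_t+b\sum\partial_{x_\delta}$. By \eqref{diag}, fixing the weight forces $\partial f_1=\partial f_2=0$. Since $\partial f_1=amt^{m-1}$ and $\partial f_2=bdt^{m+1}$, we get $\partial=0$.

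In type II, Shapiro's lemma bounds the dimension by $h^1(P_m,\mathfrak s_{i,K})$. Let $P'\subset P_m$ consist of the elements that are independent of $x$ on all planes $\delta\notin\Delta_0$. It contains the normal subgroup of $P_m$ of elements trivial on those planes, and this subgroup has no invariants in $\mathfrak s_{i,K}$. So restriction to $P'$ is injective. Now $P'$ is isomorphic to the group $P_m$ constructed with $F_0$ in place of $F$. By Lemma \ref{gen}(1), it has at most $2m^2N^2[F_0:\Q][k:\F_p]$ generators. We conclude by \eqref{d1}.
\end{proof}

For $j\leq J$, let $G_\Q$ act on $W/t^j$ through $\rho_J$. Let $\mathcal S_j(W)$ be the module of global \emph{cocycles} that restrict into $Z_v/t^j$ at $S\cup Q$ and have unramified class elsewhere. Let $D_j(W)$ be the corresponding dual Selmer group. Wiles' formula gives
\begin{equation}\label{wiles}
\len\mathcal S_j(W)-\len D_j(W)=j(\rk W+e_W).
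\end{equation}
For $j\leq j'$ we have $\mathcal S_j=\mathcal S_{j'}[t^j]$, because the $Z_v$ are saturated. We also have $D_j=D_{j'}[t^j]$, because $(W/t)^*$ has no invariants.

\begin{Prop}\label{kill}
There is a constant $M$ such that, for $J\geq M$, the set $Q$ in Proposition \ref{approx} can be enlarged by $O(\log J)$ primes so that $D_M(W)=D_{M-1}(W)$ for all $W\in\mathscr W$. Consequently $\len D_J(W)=O(\log J)$.
\end{Prop}
\begin{proof}
We always have $\len D_M(W)=O(M|Q|)$. Suppose that $D_M(W_0)\neq D_{M-1}(W_0)$ for some $W_0$. It suffices to find two more primes that lower $\sum_W\len D_M(W)$. Let $L$ be the field cut out by $\rho_J$. Let $c$ be a large constant, independent of $M$, for which Lemma \ref{indep} holds.

\emph{Two classes.} There is $\phi\in D_M(W_0)$ not killed by $t^{M-1}$. By Lemma \ref{indep}, $\phi(G_L)\supset t^c(W_0/t^M)^*$.

By \eqref{wiles} for $M$ and $M-1$, the module $\mathcal S_M(W_0)$ contains a free $O/t^M$-module of rank $\rk W_0+e_{W_0}+1$. The cocycles on $\Gamma$ with values in $W_0\otimes K/O$ that restrict into $Z_p\otimes K/O$ form a cofinitely generated module. By Lemma \ref{infl}, its corank is at most $\rk W_0+e_{W_0}$. Its finite part is bounded, since $\Gamma$ and the $\Gamma$-conjugacy class of $\rho_p$ range over a finite set. So some $f\in\mathcal S_M(W_0)$ has $t^{M-c}f|_{G_L}\neq0$. By Lemma \ref{indep}, $f(G_L)\supset t^{2c}(W_0/t^M)$.

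\emph{Two primes.} Fix $u=\exp((t+x)^mX)$ with $X$ occurring in $\mathcal Y$. For each $W$, choose a basis of $W^u$ and a basis of the torsion-free quotient of $W/(u-1)W$. They have the same size, which we call $q$.

Choose $\gamma_1,\gamma_2\in G_\Q$ with $\rho_J(\gamma_i)=u$ as follows. The first coordinate of $f(\gamma_1)$ has valuation at most $2c$. The functional $\phi(\gamma_2)$ is nonzero on the $O$-span of $t^{M-c-1}$ times the first basis vector of $W_0^u$.

Apply Lemma \ref{pair} to $V=\bigoplus_WW/t^M$ and $Y_i=\bigoplus_WW^u/t^M$. At primes added to make $\Sigma$ large, we keep the unramified condition. The resulting primes satisfy Proposition \ref{approx}(3), with $f'=0$.

Fix $W$. Consider the classes that satisfy the old conditions away from $v_1,v_2$ and have values in $W^u/t^M$ at $\tau_{v_1},\tau_{v_2}$. Record the coordinates $\mathsf y_{i,l}$ of the value at $\tau_{v_i}$ and $\mathsf w_{i,l}$ of the value at $\sigma_{v_i}$. This gives a submodule of $(O/t^M)^{4q}$. Call it $\mathcal L$ when $a_1=a_2=0$.

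Each such class has the form $h_0+h_1(y_1)+h_2(y_2)$, with $h_0$ unramified at $v_1,v_2$. The set of triples $(h_0,y_1,y_2)$ that occur does not depend on $a_1,a_2$. By Lemma \ref{indep}, we can choose $a_1,a_2$ so that the submodule is the image of $\mathcal L$ under
\begin{equation}\label{shear}
\mathsf w_{i,l}\longmapsto\mathsf w_{i,l}+\epsilon_{i,l}\,t^c\,\mathsf y_{3-i,l}.
\end{equation}
Here the $\epsilon_{i,l}\in\{0,1\}$ can be chosen freely, and separately for each $W$.

\emph{Counting lengths.} For a system $\Lambda$ of $2q$ linear forms that defines a surjection $O^{4q}\to O^{2q}$, let $\nu(\Lambda)$ be the length of the cokernel of $\Lambda:\mathcal L\to(O/t^M)^{2q}$. Let $\Lambda_\epsilon$ be the system of forms on the right of \eqref{shear}. By Poitou--Tate duality, adding $v_1,v_2$ to $Q$ changes $\len D_M(W)$ by $\nu(\Lambda_\epsilon)-\nu(\mathsf y)$.

The number $\nu(\Lambda)$ is the least valuation taken by the wedge product of the forms on the preimage of $\mathcal L$ in $O^{4q}$. Let $\Lambda$ be obtained by choosing, for each $(i,l)$, one of $\mathsf w_{i,l}$ and $\mathsf y_{3-i,l}$. Then $t^{2qc}$ times its wedge product is an $O$-linear combination of those of the $\Lambda_\epsilon$. So $\nu(\Lambda_\epsilon)\leq\nu(\Lambda)+2qc$ for some $\epsilon$.

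For $W\neq W_0$, take $\Lambda=\mathsf y$. For $W_0$, replace $\mathsf y_{2,1}$ by $\mathsf w_{1,1}$. Removing $\mathsf y_{2,1}$ lowers the length of the cokernel by at least $M-c$, by reciprocity with $\phi$. Adding $\mathsf w_{1,1}$ raises it by at most $2c$, because of $f$. The total change is at most $-M+O(1)$, with a constant independent of $M$. This is negative for large $M$.
\end{proof}

\section{Joining the Two Axes}\label{s8}
Put $A=k[U][[T]]$, and map $k[[t,x]]$ to $A$ by
\[t\mapsto(1-U^m)T^m,\qquad x\mapsto UT.\]
The point $U=0$ lies on the $t$-axis, and $U=1$ lies on the $x$-axis. Since $x^m/s\mapsto U^m$, the flags at $p$ are defined over $A$. From $\rho_J$ we obtain approximate solutions of three problems:
\[\text{(I) }G_\Q\to G(k[[t]]),\qquad\text{(II) }G_{F_1}\to\GL_2(k[[x]]),\qquad\text{(III) }G_F\to G(A).\]
In each problem, the $\rho_v$ give true local representations $\rho_w$ at the places $w$ above $S\cup Q$. We look for a representation with the given similitude character, unramified over $E$ outside $S\cup Q$, whose restriction to each $G_w$ is conjugate to a member of the following family.
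\begin{itemize}
\item Above $Q$: keep $\rho_w(\sigma_w)=\exp X$, and multiply $\rho_w(\tau_w)$ by $\exp(\sum_ic_iX^{2i-1})$.
\item Above $R$: in (II), keep $\rho_w$. In (I) and (III), keep $\rho_w|_{I_w}$, and multiply Frobenius by the Cayley transform of an element of $\g^{I_w}$. This module of invariants is formed for $\beta$ over $k[[f_0]]$ and then base changed, so it gives all the invariants on the $t$-axis.
\item Above $p$: take all lifts that preserve the flag and whose diagonal characters differ from the residual ones by characters of the maximal torsion-free abelian pro-$p$ quotient of $G_w$. In (I), also keep these characters fixed on inertia.
\end{itemize}
The first two families are parametrized by free variables. The third is defined by finitely many equations. We take these to be $h^2(G_w,\mathfrak n\otimes k)$ equations in $\dim Z^1(G_w,\mathfrak n\otimes k)$ variables over the ring of diagonal characters, where $\mathfrak n$ refers to the flag. Their Jacobian at $\rho_w$ has full rank on both axes, since $H^2(G_w,\mathfrak n_K)=0$ there.

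\begin{Prop}\label{family}
For $J$ large there are solutions $\varrho_t$ of (I) and $r$ of (II) which, together with their local data, agree with the approximate ones to precision $J/2$. They have the following properties, where $\varrho_x=\iota\circ r|_{G_F}$.
\begin{enumerate}
\item There is a connected affinoid in the disc $|U|\leq1$ over $k((T))$ that contains $0$ and $1$, with ring of power-bounded functions $A'$, and a solution $\varrho:G_F\to G(A')$ of (III). It specializes to $\varrho_t|_{G_F}$ at $U=0$ and to $\varrho_x$ at $U=1$.
\item If $G_\Q$ acts on $W\in\mathscr W$ through $\varrho_t$ or $r$, the Selmer group of $W_K$ defined by the conditions of Section \ref{s7} has dimension $e_W$.
\end{enumerate}
\end{Prop}
\begin{proof}
By Lemma \ref{pres}, each problem is a finite system of power series equations $\Phi(\mathbf y)=0$, and we have a solution to precision $J$. We claim that the cokernel of the Jacobian, to that precision, has length $O(\log J)$. In (III) the claim refers to $U=0$ and $U=1$.

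Let $\mathcal N_w$ be the tangent module of the family at $w$, to precision $J$. Its length is $J$ times the number of variables minus equations, with a bounded error that occurs only above $p$. Let $Z'_w$ be the image of $\mathfrak h\oplus\mathcal N_w$ in the local cocycles, and let $D'$ be the dual Selmer group for the conditions $Z_w'$. The kernel of the Jacobian is the fibre product of the global cocycles with $\bigoplus_w(\mathfrak h\oplus\mathcal N_w)$. By Wiles' formula its length is
\[J(a-b)+\sum_w\len\mathcal N_w+\len D',\]
with $a-b$ as in Lemma \ref{pres}. So the cokernel has length $\len D'+O(1)$.

By Shapiro's lemma, the adjoint module corresponds to a sum of members of $\mathscr W$. The modules $Z'_w$ contain a fixed power of the uniformizer times the $Z_v$. This power is uniform for $v\in Q$, because the elements $\rho_v(\sigma_v)$ lie in finitely many $P$-conjugacy classes. Proposition \ref{kill} and the bound $|Q|=O(\log J)$ give $\len D'=O(\log J)$, which proves the claim.

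So in each case some maximal minor of the Jacobian has valuation at most $e$, where $e=O(\log J)$. Hensel's lemma gives $\varrho_t$ and $r$.

(1) The local families in (I) and (II) map into those in (III). So $\varrho_t$ and $\varrho_x$ are exact solutions of (III) at $U=0$ and $U=1$. Correcting by linear interpolation, we get $\mathbf y$ over $A$ that takes these two values and satisfies $\Phi(\mathbf y)\equiv0\pmod{T^{2e+1}}$.

Let $\Theta_0,\Theta_1\in A$ be maximal minors that have valuation at most $e$ at $U=0$ and $U=1$ respectively. Put $\Theta=(1-U)\Theta_0+U\Theta_1$. The affinoid $\{|\Theta|\geq|T|^e\}$ is a closed disc with finitely many open discs removed. So it is connected, and it contains $0$ and $1$.

Over its ring $A'$ there is a matrix $C$ with $\op{Jac}(\mathbf y)C=T^e$. We have
\[\Phi(\mathbf y+T^eC\mathbf v)=\Phi(\mathbf y)+T^{2e}(\mathbf v+\text{terms of degree at least $2$ in }\mathbf v).\]
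This has a unique zero $\mathbf v$ with entries in $TA'$. By uniqueness, $\mathbf v$ vanishes at $U=0$ and $U=1$.

(2) Let $Z_v^{\rm new}$ be the lattices defined by the true representations. They have the same ranks as the $Z_v$. Up to a conjugation close to $1$, we have not changed $\sigma_v$ for $v\in Q$, inertia for $v\in R$, or the flags at $p$. Also $H^2(G_p,W^{++})$ has bounded exponent. Hence, for a constant $c$, each element of $t^cZ_v$ is congruent modulo $t^{J/2-c}$ to an element of $Z_v^{\rm new}$. Both lattices are saturated, so they agree modulo $t^M$.

The equality $D_M=D_{M-1}$ therefore holds for the true representations. So $D_j$ stays bounded as $j\to\infty$, and \eqref{wiles} gives the dimension.
\end{proof}

We now fix a large $J$. The approximate representations contain fixed congruence subgroups in their images. So $\varrho_t$ and $\varrho_x$ are absolutely irreducible on $G_E$, and $\g_K$ is absolutely irreducible under $\varrho_t$.

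\section{Automorphy}\label{s9}
\subsection{The automorphic locus}
The places of $F$ above $S\cup Q$ split in $E$, and we choose one place of $E$ above each. Let $R_F$ be the set of places of $F$ above $R$. Fix a tuple $\boldsymbol\zeta$ of $N$ distinct $p$-th roots of unity with product $1$. Let $\xi=(\xi^{(1)},\dots,\xi^{(N)})$ be either $\boldsymbol\zeta$ or $\mathbf 1=(1,\dots,1)$.

Let $\cP^\xi$ be the complete Noetherian local $\cO$-algebra that classifies the following data (see \cite{Che}): an $N$-dimensional pseudocharacter $\op{tr}$ of $G_{E,S\cup Q}$ lifting the trace of $\bp$, and, for $w\mid p$, residually trivial characters $\psi_{w,1},\dots,\psi_{w,N}$ of the maximal torsion-free abelian pro-$p$ quotient of $G_w$. We require:
\begin{itemize}
\item the determinant is $\kappa^n$, and $\op{tr}(\mathbf cg\mathbf c)=\kappa(g)\op{tr}(g^{-1})$, where $\mathbf c$ is complex conjugation;
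\item for $w\mid p$, each $g\in G_w$ has characteristic polynomial $\prod_i(X-\psi_{w,i}(g))$, and every product $(g_1-\psi_{w,1}(g_1))\cdots(g_N-\psi_{w,N}(g_N))$ with $g_i\in G_w$ lies in the kernel of $\op{tr}$;
\item for $w\in R_F$, the characteristic polynomial of $\tau_w$ is $\prod_i(X-\xi^{(i)})$;
\item above $Q$, the pseudocharacter is $\sum_{i=0}^{N-1}\chi^{-i}$.
\end{itemize}
The two rings $\cP^\xi$ agree modulo $\varpi$. The representations $\varrho_t$, $\varrho_x$ and $\varrho$ define points of their common special fibre. A $\bar\Q_p$-point is \emph{arithmetic} if the $\psi_{w,i}$ are locally algebraic and their Hodge--Tate weights increase strictly with $i$, at every embedding.

\begin{Prop}\label{hida}
There are closed subsets $\cA^\xi\subset\Spec\cP^\xi$ such that:
\begin{enumerate}
\item every irreducible component of $\cA^\xi$ has dimension $1+(N-1)d$;
\item $\cA^{\boldsymbol\zeta}$ and $\cA^{\mathbf1}$ have the same special fibre;
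\item an irreducible arithmetic point of $\cP^{\mathbf1}$ lies in $\cA^{\mathbf1}$ if and only if it is attached to a regular algebraic cuspidal automorphic representation of $\GL_N(\mathbb A_E)$.
\end{enumerate}
\end{Prop}
\begin{proof}
This is Hida theory for definite unitary groups, with the determinant fixed. The Dirichlet character $\chi^{1-N}\kappa^{-1}$ is even, and is ramified only at primes that split in the imaginary quadratic field cut out by $\eta$. So it is the restriction of a Hecke character $\theta$ of that field, of order prime to $p$ and ramified at no more than one place above each prime of $S$. On $G_E$ we have $\theta\theta^{\mathbf c}\kappa=\chi^{1-N}$, and $\theta$ is unramified outside $p$.

Since $d$ is even and $Q$ splits in $F$, there is a unitary group in $N$ variables for $E/F$ that is compact at infinity, is given by a division algebra above $Q$, and is quasi-split at the other finite places. Use Iwahori level with the character $\xi$ above $R$. Use principal congruence level above one further prime whose Frobenius in $\Omega$ is $z$. Use maximal level at the other places not above $p$.

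The extra prime makes the level sufficiently small. It introduces no ramification in lifts of $\bp\theta$, because it is not $1$ modulo $p$ and $\bp\theta$ is scalar there.

Let $\Lambda$, of dimension $1+Nd$, parametrize the restrictions to inertia of the $\psi_{w,i}$. We quote the following facts from \cite[\S2]{Ger} and \cite[\S4]{Tho}, with base change and descent as in \cite{Lab}.
\begin{itemize}
\item The module of ordinary $\Lambda$-adic forms, localized at $\bp\theta$, is finite free over $\Lambda$. Its reduction modulo $\varpi$ is independent of $\xi$ as a Hecke module.
\item Its Hecke algebra $\mathbb T^\xi$ carries a pseudocharacter and characters at $p$. After twisting by $\theta^{-1}$ they satisfy the conditions above, except that the determinant varies and an unramified twist is allowed above $Q$.
\item The irreducible arithmetic points of $\mathbb T^{\mathbf1}$ are those of the ordinary, conjugate self-dual, cuspidal representations of this level that are unramified twists of Steinberg above $Q$.
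\end{itemize}

After the twist by $\theta^{-1}$, let $\omega$ be the determinant divided by $\kappa^n$. This character is anticyclotomic and unramified outside $p$, so it factors through a finitely generated $\Z_p$-module of rank $d$. Impose $d$ equations on $\mathbb T^\xi$ that make $\omega$ trivial on an open submodule. The quotient is equidimensional of dimension $1+(N-1)d$. Twisting by $\omega^{-1/N}$ makes it a finite $\cP^\xi$-algebra. Let $\cA^\xi$ be the image of its spectrum.

The three assertions follow. For (3), note that twists of finite order preserve automorphy. Note also that, by local-global compatibility, a cuspidal representation giving an arithmetic point of $\cP^{\mathbf1}$ is ordinary, Iwahori-spherical above $R$, and Steinberg above $Q$.
\end{proof}

\subsection{The symmetric power}
We use two theorems on Hilbert modular forms. Put $\kappa_1=[\bar\kappa_1]\langle\chi\rangle^{-1}$. Let $\cR^{\rm ord}$ classify the pseudodeformations of $1+\bar\kappa_1$ over $F_1$ that have determinant $\kappa_1$, are unramified outside a given finite set, and are reducible above $p$.

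The field $F_1$ is abelian and $p$ is unramified in it. The character $\bar\kappa_1$ is odd, extends to $G_\Q$, and is nontrivial at each place above $p$. Under these hypotheses, Pan's form \cite[\S5.1]{Pan} of the Skinner--Wiles theorem says two things. First, $\cR^{\rm ord}$ is finite over the weight algebra, which has dimension $1+d_1$. Second, its irreducible $\bar\Q_p$-points that are ordinary of regular algebraic weight come from twists of Hilbert modular forms.

The second theorem is that of Newton and Thorne \cite{NT}: all symmetric powers of a regular algebraic cuspidal representation of $\GL_2$ without CM, over a totally real field, are cuspidal automorphic.

\begin{Prop}\label{start}
The point $\varrho_x$ lies in $\cA^{\mathbf1}$.
\end{Prop}
\begin{proof}
Consider the lifts of $\bar r|_{G_{F_1}}$ with determinant $\kappa_1$ that preserve a lift of the standard line above $p$, lie in $\cR_v^{\rm St}$ above $Q$, and are unramified over $E$ elsewhere. The local rings above $p$ have relative dimension at least $5$. By Lemma \ref{pres}, all components of the ring of such lifts have dimension at least $4+d_1$.

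Choose a component through $r$, and let $\cZ$ be the closure of its image in $\Spec\cR^{\rm ord}$. Since $r$ is absolutely irreducible, the fibre at $r$ has dimension at most $3$. Hence $\dim\cZ\geq1+d_1$, and $\cZ$ is finite and surjective over weight space.

The irreducible arithmetic points are therefore Zariski dense in $\cZ$. They are ordinary, because the identities expressing this are closed conditions. So they are modular. They are Steinberg above $Q$, hence not CM. Their $(N-1)$-st symmetric powers are automorphic over $E$, by \cite{NT} and solvable base change. These lie in $\cA^{\mathbf1}$, and $\varrho_x$ is in their closure.
\end{proof}

\subsection{Moving along the family}
Let $\mathbf x$ be $\varrho_t$ or $\varrho_x$, with coefficient ring written as $k[[t]]$. Let $\widehat\cP^\xi_{\mathbf x}$ be the completed local ring of $\cP^\xi[[t]]$ at the kernel of the map to $k[[t]]$. It is an algebra over the completion of $\cO[[t]]_{(\varpi)}$, and tangent spaces will be taken relative to this ring. A component of $\cP^\xi$ through $\mathbf x$ gives components of $\widehat\cP^\xi_{\mathbf x}$ of the same dimension. Since $\mathbf x$ is absolutely irreducible, the pseudocharacter over $\widehat\cP^\xi_{\mathbf x}$ is the trace of a representation, unique up to conjugation \cite[Theorem 2.22]{Che}.

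\begin{Lemma}\label{tangent}
At $\varrho_x$, the tangent vectors that are trivial at $R_F$ form a space of dimension at most $(N-1)d-(N^2-1)|R_F|$. At $\varrho_t$, those that are unramified at $R_F$ form a space of dimension at most $(N-1)d$.
\end{Lemma}
\begin{proof}
A tangent vector is a deformation over $K[\varepsilon]$. The polarization and the determinant identify it with a class in $H^1(G_F,(\g\oplus\mathfrak p\otimes\eta)_K)$. Above $Q$, the matrix of $\sigma_w$ is regular and its characteristic polynomial is constant, so the class is trivial on $\sigma_w$.

Above $p$, let $V_N$ be the underlying module, and put $V_{i-1}=\sum_{g\in G_w}(g-\psi_{w,i}(g))V_i$. Then $V_0=0$, and $G_w$ acts on $V_i/V_{i-1}$ by $\psi_{w,i}$. Some element of $G_w$ has distinct eigenvalues over $K$, so the $V_i$ form a flag lifting the given one.

The class thus satisfies the conditions of Section \ref{s7}, except that the weight need not be fixed. This adds at most $n$ dimensions in type I. Now sum the numbers \eqref{eW}, using Proposition \ref{family}(2).
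\end{proof}

Call an absolutely irreducible point of $\Spec\cP^{\mathbf1}$ \emph{minimal} if, for every $w\in R_F$, the image of $\tau_w$ has the same Jordan type as $\br(\tau_w)$.

\begin{Prop}\label{spread}
Let $\cZ\subset\Spec\cP^{\mathbf1}$ be an irreducible closed subset that contains $\varrho_t$ and whose generic point is minimal. Then $\cZ\subset\cA^{\mathbf1}$.
\end{Prop}
\begin{proof}
\emph{The point $\varrho_x$.} Let $\cR^\xi$ be the completed tensor product, over $w\in R_F$, of the rings of $\GL_N$-valued lifts of the trivial representation with determinant $\kappa^n$ for which $\tau_w$ has eigenvalues $\xi$. We use the following facts from \cite[\S3]{Tay} and \cite[Lemma 3.3]{BLGHT}; fixing the determinant removes one free variable at each place, since $p\nmid N$.
\begin{itemize}
\item The two rings agree modulo $\varpi$. All their components have dimension $1+(N^2-1)|R_F|$ and generic characteristic zero.
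\item $\Spec\cR^{\boldsymbol\zeta}$ is irreducible.
\item Each component of the special fibre of $\cR^{\mathbf1}$ lies on a unique component.
\end{itemize}
These properties pass to the completion $\widehat\cR^\xi$ of $\cR^\xi[[t]]$ at the maximal ideal of $\cR^\xi$. Indeed, this operation preserves irreducibility: applied to the normalization of a complete local domain, it gives a ring that is normal by excellence and is still local.

The representation $\varrho_x$ is trivial at $R_F$. By Lemma \ref{tangent} there are surjections
\begin{equation}\label{surj}
\widehat\cR^\xi[[y_1,\dots,y_a]]\to\widehat\cP^\xi_{\varrho_x},\qquad a=(N-1)d-(N^2-1)|R_F|,
\end{equation}
which we choose to agree modulo $\varpi$. The sources have dimension $1+(N-1)d$.

By Propositions \ref{hida} and \ref{start}, the preimage of $\cA^\xi$ is a nonempty union of components of the source. For $\xi=\boldsymbol\zeta$ it is therefore everything. So for $\xi=\mathbf1$ it contains the whole special fibre, and by the third fact it is again everything.

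\emph{The family.} Expanding $\varrho$ in powers of $U-1$ gives a point of $\widehat\cP^{\mathbf1}_{\varrho_x}$. It is minimal, because $t\neq0$ in $A'$.

In the scheme of pairs $(\sigma_w,\tau_w)$ with $\tau_w$ unipotent, the locus where $\tau_w$ has a given Jordan form is smooth over $\cO$ of relative dimension $N^2-1$. Its closure is therefore a union of components. It follows that our point lies on a component of the source of \eqref{surj} whose generic point is minimal. The closure $\mathcal C$ of the image of this component in $\Spec\cP^{\mathbf1}$ is a component of $\cA^{\mathbf1}$.

The affinoid is connected, so expansion at $U=1$ is injective on $A'$. Hence $\mathcal C$ contains the whole family $\varrho$, and in particular $\varrho_t$.

\emph{The point $\varrho_t$.} Give $\mathcal C\cup\cZ$ its reduced structure. The corresponding quotient of $\widehat\cP^{\mathbf1}_{\varrho_t}$ is reduced, by excellence. Over this quotient, each $(\tau_w-1)^i$ has the same rank at the generic points as at the closed point, so its image is a direct summand. In a first-order deformation $\tau_w$ therefore stays in its conjugacy class. Thus all tangent vectors are unramified at $R_F$.

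By Lemma \ref{tangent}, the embedding dimension is at most $1+(N-1)d=\dim\mathcal C$. The local ring is therefore regular, hence a domain, and $\cZ\subset\mathcal C$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Since $3j_0>(2N-2)(a_0+1)$, the representation
\[\varrho'=\lambda(t^{a_0+1})^{-1}\,\varrho_t\,\lambda(t^{a_0+1})\]
has values in $G(k[[t]])$ and lifts $\br$. For the same reason, its flag at $p$ lifts the standard flag, and $\varrho'|_{I_v}$ is strictly conjugate to $\br|_{I_v}$ for $v\in R$.

Let $\cR$ be the $\cO[[t]]$-algebra that classifies lifts of $\br$ with similitude $\kappa$, unramified outside $S\cup Q$, with the following local data.
\begin{itemize}
\item At $p$, a stable isotropic flag lifting the standard one, on whose $i$-th graded piece inertia acts by
\[[\varphi_i]\,\langle\chi\rangle^{-\ell_i}\,\Psi_{t^m}^{N+1-2i}.\]
By \eqref{h3}, this local problem is formally smooth of relative dimension $\dim\g+\dim\mathfrak n$.
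\item At $v\in R$, the lift is minimally ramified. By \cite{Boo}, this condition is formally smooth of relative dimension $\dim\g$. Its points are the lifts that are conjugate on inertia to a fixed lift over $\cO$, in which $\tau_v$ is unipotent of the same Jordan type as $\br(\tau_v)$.
\item At $v\in Q$, the lift lies in $\cR_v^{\rm St}$.
\end{itemize}
By Lemma \ref{pres} and oddness, all components of $\cR$ have dimension at least $2+\dim\g$.

The lift $\varrho'$ defines a surjection $\cR\to k[[t]]$, with kernel $\mathfrak q$. Since $e_\g=0$, Proposition \ref{family}(2) shows that the tangent space at $\mathfrak q$, relative to $\cO[[t]]$, consists of coboundaries. So $\cR_{\mathfrak q}$ is regular of dimension $1+\dim\g$. Let $\cZ'$ be the unique component through $\mathfrak q$. By Proposition \ref{spread}, restriction to $G_E$ maps $\cZ'$ into $\cA^{\mathbf1}$.

It remains to find an arithmetic point on $\cZ'$. Write $\cZ'=\Spec\cO[[t,y_1,\dots,y_a]]/I$. There are $a-\dim\g$ elements $\Phi_i\in I$ whose Jacobian with respect to the $y_j$ has full rank at $\mathfrak q$. There is also $h\notin\mathfrak q$ with $hI\subset(\Phi_i)$. We may assume that $\g$ is absolutely irreducible wherever $h\neq0$.

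Let $\zeta$ be a root of unity of large $p$-power order. Let $\cO'$ be the ring of integers of a finite extension containing $t_0$ with $t_0^m=\zeta-1$. Composing with $k[[t]]\to\cO'/\varpi$, $t\mapsto t_0$, gives a solution of the equations $\Phi_i=0$ modulo $\varpi$. At this solution, $h$ and some maximal minor of the Jacobian have valuations that are fixed multiples of the valuation of $t_0$. These tend to zero as the order of $\zeta$ grows. By Hensel's lemma there is then an $\cO'$-point of $\cZ'$ with $t=t_0$ and $h\neq0$.

Let $\rho$ be the corresponding lift of $\br$. The character $\Psi_{\zeta-1}$ has finite order, so $\rho$ is ordinary with Hodge--Tate weights $\ell_i$. The Lie algebra of the Zariski closure of its image meets $\g$ in a submodule. This submodule is nonzero because the weights are distinct, so it is all of $\g$. As $\kappa$ has infinite order, the image is Zariski dense in $G$.

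By Proposition \ref{hida}(3), $\rho|_{G_E}$ is automorphic. Since $E/\Q$ is abelian and $\rho|_{G_E}$ is irreducible, $\rho$ is automorphic over $\Q$, by solvable descent \cite[Lemma 2.2.2]{BLGGT}.\qed

\section{Examples}
The restriction of $\sigma_\alpha$ to $I_p$ is a power $\bar\chi^{a_\alpha}$. If $p-1$ and all the $a_\alpha$ have a common prime factor, then no product of the $\sigma_\alpha$ agrees with $\bar\chi$ on $I_p$. Conditions \eqref{h2} and \eqref{h3} then both hold.

\begin{Cor}
Let $n\geq2$ and $p>4n$, and let $\br:G_\Q\to\op B(\bar\F_p)$ be odd. The conclusion of Theorem \ref{main} holds if the semisimplification of $\br$ is unramified at $p$. It also holds if the diagonal characters are powers of $\bar\chi^e$ for some divisor $e>1$ of $p-1$.
\end{Cor}

In both cases the extension classes are arbitrary. For every regular prime $p\geq23$, Ray \cite[\S8]{Ray} constructs an odd representation $G_{\Q,\{p\}}\to\GSp_4(\F_p)$ with diagonal characters $\bar\chi^3,1,\bar\chi^6,\bar\chi^9$, whose image contains the full unipotent subgroup.

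\begin{Cor}
If $p\equiv1\pmod3$, for instance if $p=31$, these representations arise from cuspidal automorphic representations of $\GL_4(\mathbb A_\Q)$ of weight zero, with Zariski dense Galois image in $\GSp_4$.
\end{Cor}

\end{document}
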